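\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\Leb}{\mathsf{Leb}}
\newcommand{\Zl}{\Z[\lambda^{\pm1}]}
\newcommand{\gl}{\langle\lambda\rangle}
\DeclareMathOperator{\osc}{\mathsf{osc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Pisot numbers and the optimal regularity\\ of piecewise affine groups}
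\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every Bieri--Strebel group of piecewise affine homeomorphisms and every $r\ge1$, whether the group has a faithful $C^r$ action on a connected one-manifold. A faithful $C^1$ action exists if and only if the slope group is generated by a Pisot number $\lambda$ and the breakpoints lie in a rescaled copy of $\Zl$. In that case a faithful $C^r$ action exists if and only if $\theta\lambda^{r-1}<1$, where $\theta$ is the largest modulus of the other conjugates of $\lambda$, and it can be chosen conjugate to the natural action.

This removes the arithmetic hypothesis from a non-embedding theorem of Bonatti, Lodha and Triestino and gives its optimal form on the real line. It also shows that the Thompson--Stein groups, such as $F(2,3)$ and $T(2,3)$, have no faithful $C^1$ action, and that the golden ratio Thompson group is $C^r$-smoothable exactly for $r<2$.
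\end{abstract}

\tableofcontents

\section{Introduction}

Some groups of piecewise affine homeomorphisms become groups of diffeomorphisms after a change of coordinates. The basic example is Thompson's group $T$, by a theorem of Ghys and Sergiescu \cite{GS}. Bonatti, Lodha and Triestino \cite{BLT} showed that very similar groups have no faithful $C^1$ action on the closed interval or the circle. Their obstruction is that a breakpoint is forced to be a hyperbolic fixed point. In this paper we find exactly when this obstruction is present for the groups of Bieri and Strebel \cite{BS}, and we show that there is no other.

We begin with the groups that are the main subject of \cite{BLT}. For $\lambda>1$, let $G_\lambda$ be generated by the three homeomorphisms of $\R$
\[
f_\lambda(x)=\lambda x,\qquad g(x)=x+1,\qquad
h_\lambda(x)=\begin{cases}x&\text{if }x\le0,\\ \lambda x&\text{if }x>0.\end{cases}
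\]
By \cite[Thms.~1.1 and 2.5]{BLT}, this group has no faithful $C^1$ action on $[0,1]$ or on the circle if $\lambda$ is \emph{Galois hyperbolic}, that is, algebraic with no conjugate of modulus one. For $[0,1]$, Brum, Matte Bon, Rivas and Triestino \cite{BMRT} extended this to all $\lambda>1$. The hyperbolic fixed point comes from a result of Bonatti, Monteverde, Navas and Rivas \cite{BMNR} which requires the interval to be compact.

Recall that a \emph{Pisot number} is a real algebraic integer $\lambda>1$ whose other conjugates have modulus less than one. We write $\theta(\lambda)$ for the largest of these moduli, with $\theta(\lambda)=0$ if $\lambda\in\Z$, and we put
\[
\alpha(\lambda)=\frac{\log(1/\theta(\lambda))}{\log\lambda}\in(0,\infty].
\]

\begin{thm}\label{t:G}
Let $\lambda>1$ and $1\le r<\infty$. The group $G_\lambda$ embeds in $\Diff^r(\R)$ if and only if $\lambda$ is a Pisot number and $r<1+\alpha(\lambda)$. If $\lambda$ is not a Pisot number, then $G_\lambda$ has no faithful $C^1$ action on any connected one-manifold.
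\end{thm}

Pisot numbers are Galois hyperbolic. So the last assertion covers all the parameters left open in \cite{BLT}, and no group $G_\lambda$ has a faithful $C^1$ action on the closed interval or the circle.

Our argument only looks at a small interval in the interior of the manifold. For this reason it also applies to groups which contain no nonabelian affine group.

\begin{thm}\label{t:Stein}
Let $n_1,\ldots,n_k\ge2$ be multiplicatively independent integers, with $k\ge2$. The Thompson--Stein groups $F(n_1,\ldots,n_k)$ and $T(n_1,\ldots,n_k)$ have no faithful $C^1$ action on any connected one-manifold. Every $C^1$ action of $T(2,3)$ on the circle is trivial.
\end{thm}

The last statement solves a problem posed in \cite[\S4.3]{BLT}. Both theorems are special cases of the classification in Theorem~\ref{t:main}.

Section~\ref{s:def} fixes the notation, Section~\ref{s:mech} states the classification and explains its proof, and Section~\ref{s:hist} compares it with earlier work. The smooth actions are constructed in Section~\ref{s:smooth}. Sections~\ref{s:C1} and~\ref{s:Holder} prove rigidity results for affine groups, and Section~\ref{s:PL} applies them to piecewise affine groups.

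\section{Definitions and notation}\label{s:def}

One-manifolds may be noncompact and may have boundary. For $0<\alpha<1$, a map is $C^{1+\alpha}$ if its derivative is locally $\alpha$-H\"older, and similarly for other nonintegral exponents. An action is \emph{$C^r$-smoothable} if it is topologically conjugate to an action by $C^r$ diffeomorphisms.

By a \emph{pair} $(A,\Lambda)$ we mean a nontrivial subgroup $\Lambda\subset\R_{>0}$ together with a nonzero additive subgroup $A\subset\R$ such that $\Lambda A=A$. Then $A$ is dense in $\R$. Neither group is assumed to be countable. We write $\Aff(A,\Lambda)$ for the group of maps $x\mapsto sx+a$ with $s\in\Lambda$ and $a\in A$.

\begin{dfn}
Let $I\subset\R$ be an interval with nonempty interior. The \emph{Bieri--Strebel group} $G(I;A,\Lambda)$ consists of the homeomorphisms of $I$ that are piecewise in $\Aff(A,\Lambda)$, with finitely many breakpoints, all in $A$. For $0<\ell\in A$, the group $T(\ell;A,\Lambda)$ of homeomorphisms of $\R/\ell\Z$ is defined in the same way.
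\end{dfn}

We have $G_\lambda=G(\R;\Zl,\gl)$. Indeed $f_\lambda$ and $g$ generate $\Aff(\Zl,\gl)$, and breakpoints can be removed one at a time by composing with conjugates of powers of $h_\lambda$. The Thompson--Stein groups are $G([0,1];A,\Lambda)$ and $T(1;A,\Lambda)$ for $A=\Z[1/(n_1\cdots n_k)]$ and $\Lambda=\langle n_1,\ldots,n_k\rangle$.

\begin{dfn}
The pair $(A,\Lambda)$ is a \emph{Pisot pair} if $\Lambda=\gl$ for a Pisot number $\lambda$, and $A\subset s\,\Zl$ for some real $s\ne0$. We set
\[
r(A,\Lambda)=\begin{cases}1+\alpha(\lambda)&\text{if $(A,\Lambda)$ is a Pisot pair},\\ 1&\text{otherwise}.\end{cases}
\]
\end{dfn}

\begin{rem}\label{r:cyclic}
If $(A,\Lambda)$ is not a Pisot pair, there is $\lambda\in\Lambda$, $\lambda>1$, such that $(A,\gl)$ is not a Pisot pair. This is clear if $\Lambda$ is cyclic. Otherwise $\Lambda$ is dense in $\R_{>0}$, and the interval $(1,1.3)$ contains no Pisot number \cite{Siegel}.
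\end{rem}

We denote by $\|x\|$ the distance from $x$ to $\Z$, and put $e_k(x)=e^{2\pi ikx}$. \emph{Periodic} means invariant under $x\mapsto x+1$. For a periodic function $w$, the mean $\int w$, the norms $\|w\|_p$ and the Fourier coefficients $\widehat w(k)$ refer to Lebesgue measure on $\R/\Z$. Finally $\osc(w,I)=\sup_Iw-\inf_Iw$. The constants $c,C>0$ may change from line to line.

\section{The mechanisms}\label{s:mech}

Our main result is the following.

\begin{thm}\label{t:main}
Let $G$ be one of the groups $G(I;A,\Lambda)$ or $T(\ell;A,\Lambda)$, and let $1\le r<\infty$. The following are equivalent:
\begin{enumerate}[(1)]
\item the natural action of $G$ is $C^r$-smoothable;
\item $G$ has a faithful $C^r$ action on some connected one-manifold;
\item $r<r(A,\Lambda)$.
\end{enumerate}
In particular, $G$ has a faithful $C^1$ action on a connected one-manifold if and only if $(A,\Lambda)$ is a Pisot pair.
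\end{thm}

\begin{ex}\label{ex}
Take $A=\Zl$ and $\Lambda=\gl$. The threshold $r(A,\Lambda)$ is $2$ for the golden ratio, and $3/2$ for the real root of $X^3-X-1$. If $\lambda^2=a\lambda+b$ with integers $1\le b\le a$, it is $2-\log b/\log\lambda$; these values are dense in $[1,2]$. There is no faithful $C^1$ action if $\lambda$ is $3/2$, $\sqrt2$, a Salem number or transcendental. There is none either for the pair $(\Z[1/6],\langle2\rangle)$.
\end{ex}

As in \cite{BLT}, the contradiction comes from a map which is the identity on one side of a point and a homothety on the other. What is new is a local reason for the homothety to be hyperbolic. For actions of affine groups it takes the following form.

\begin{thm}\label{t:affine}
Suppose that $(A,\Lambda)$ is not a Pisot pair. Let $\rho\colon\Aff(A,\Lambda)\to\Diff^1_+(\R)$ be a morphism, and let $\pi\colon\R\to\R$ be a continuous nondecreasing surjection with $\pi\circ\rho(\gamma)=\gamma\circ\pi$ for all $\gamma$. Then $\pi$ is a homeomorphism. If $\gamma$ has slope $s\neq1$, then $\rho(\gamma)$ has derivative $s$ at its fixed point.
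\end{thm}

The first mechanism is averaging. We push Lebesgue measure forward by $\pi$ to a periodic measure $\mu$, and study the function $x\mapsto\log\mu([x,x+t))$. The passage from scale $t$ to scale $\lambda t$ is governed by a Markov operator on the circle: lift a point to $\R$ at random, multiply it by $\lambda$, and project it back. For a suitable law of the lift, this operator sends each character to a multiple of a character. By a theorem of Pisot, a nontrivial character can survive iteration only if $\lambda$ is a Pisot number. When none survives, $\mu$ scales in the same way at \emph{every} point, including the breakpoints.

The second mechanism treats Pisot numbers. The surviving frequencies $k_n$ grow like $\lambda^n$, and a fixed finite set of translations changes their phases by about $\theta(\lambda)^n$. In class $C^{1+\alpha}$, these translations distort $\mu$ at scale $\lambda^{-n}$ by $O(\lambda^{-\alpha n})$ on average. Comparing the two quantities eliminates these frequencies when $\alpha\ge\alpha(\lambda)$.

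The third is a construction below the threshold, which extends that of Ghys and Sergiescu. It also shows that Theorem~\ref{t:affine} fails for every Pisot pair.

\section{Historical background}\label{s:hist}

\subsection{Rigidity of multipliers}

For actions on a compact interval, the equality between derivative and slope is due to Bonatti, Monteverde, Navas and Rivas \cite[\S4.3]{BMNR}. They observed that it fails on the line for $\lambda=2$ \cite[Rem.~4.14]{BMNR}. Theorem~\ref{t:affine} identifies the arithmetic reason for this failure. A related contrast between $C^2$ rigidity and $C^{1+\alpha}$ flexibility, for actions of $\Z\ltimes_\lambda\R$ on the torus, was found by Dong and Shi \cite{DS}.

\subsection{Thompson--Stein groups}

These groups were studied by Stein \cite{Stein}. Liousse \cite{Liousse} showed that $C^9$ actions of $T(2,3)$ on the circle are trivial, and \cite{BLT} lowered the regularity to $C^2$. In \cite{BMRT}, faithful $C^r$ actions of $F(n_1,\ldots,n_k)$ on the line are excluded for $r>1$. These arguments rely on linearization or on the structure of centralizers, and neither tool is available in class $C^1$.

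We do make essential use of the $C^1$ rigidity theorem for locally moving groups from \cite{BMRT}. It reduces the study of arbitrary actions to that of actions semiconjugate to the natural one.

\subsection{Irrational slopes}

Let $\tau$ be the golden ratio. Cleary's group $F_\tau=G([0,1];\Z[\tau],\langle\tau\rangle)$ is finitely presented \cite{Cleary}, and Hyde and Moore \cite{HM} proved that it does not embed in Thompson's group $F$. The problem of its smoothability is raised in \cite{BMRT}. Triestino \cite{Triestino} combined \cite{BMRT}, \cite{HM} and Herman--Yoccoz theory to exclude sufficiently regular faithful actions for a class of piecewise affine groups. By Theorem~\ref{t:main}, $F_\tau$ is $C^r$-smoothable for every $r<2$ and has no faithful $C^2$ action.

Finitely generated groups of any prescribed critical regularity were constructed by Kim and Koberda \cite{KK}. Example~\ref{ex} shows that a dense set of values in $[1,2]$ already occurs among Bieri--Strebel groups.

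\section{Smooth actions for Pisot slopes}\label{s:smooth}

For integer slopes the next result is the construction of \cite{GS}. The H\"older estimate in the proof is of the kind used for stable holonomies in hyperbolic dynamics.

\begin{prop}\label{p:smooth}
Let $\lambda$ be a Pisot number and $1\le r<1+\alpha(\lambda)$. There is an increasing homeomorphism $H$ of $\R$ such that $H^{-1}G_\lambda H\subset\Diff^r_+(\R)$, and $H^{-1}f_\lambda H$ has derivative $1$ at its fixed point.
\end{prop}

\begin{proof}
Fix $L>\lambda$. Choose a $C^\infty$ map $\varphi\colon\R\to\R$ with $\varphi(0)=0$ such that $\varphi'$ is periodic with mean $\lambda$, satisfies $1<\varphi'\le L$ outside $\Z$, and $\varphi'-1$ vanishes to infinite order on $\Z$. Then $\varphi(x+k)=\varphi(x)+\lambda k$ for $k\in\Z$. As $\varphi-f_\lambda$ is bounded, the limit
\[
H=\lim_{n\to\infty}\lambda^{-n}\varphi^n
\]
is uniform. The map $H$ is continuous and nondecreasing, $H-\mathrm{id}$ is bounded, $H(0)=0$, and $H\circ\varphi=\lambda H$.

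If $x<y$, the differences $\varphi^n(y)-\varphi^n(x)$ increase at each step by at least $\min_z\int_z^{z+y-x}(\varphi'-1)>0$. They are therefore unbounded, and so is
\[
\lambda^n(H(y)-H(x))=H(\varphi^n(y))-H(\varphi^n(x)).
\]
Thus $H$ is a homeomorphism.

We have $H^{-1}f_\lambda H=\varphi$. The map $H^{-1}h_\lambda H$ is the identity to the left of $0$ and is $\varphi$ to the right, so it is a $C^\infty$ diffeomorphism. It remains to study $H^{-1}gH$. Let $k_n\in\Z$ be the trace of $\lambda^n$, and put
\[
g_n(x)=\varphi^{-n}(\varphi^n(x)+k_n).
\]
Then $H(g_n(x))=\lambda^{-n}(\lambda^nH(x)+k_n+O(1))\to H(x)+1$, so $g_n\to H^{-1}gH$ pointwise. If $\lambda\in\Z$, then $g_n=g$ and we are done.

Otherwise let $\theta=\theta(\lambda)$ and let $d\geq 2$ be the degree of $\lambda$. The norm of $\lambda$ is a nonzero integer, so $\lambda\theta^{d-1}\ge1$, that is,
\begin{equation}\label{e:degree}
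\alpha(\lambda)\le 1/(d-1).
\end{equation}
We may thus assume that $r=1+\beta$ with $0<\beta<\alpha(\lambda)\le1$. We take $L$ so close to $\lambda$ that $\theta L^\beta<1$.

Fix $n$. For $0\le i\le n$ consider the functions $x_i=\varphi^i$, $y_i=\varphi^i\circ g_n$ and $z_i=y_i-x_i-k_i$. The constants below do not depend on $i$ or $n$. We have $z_n=0$ and
\[
\varphi(y_i)-\varphi(x_i+k_i)=z_{i+1}+k_{i+1}-\lambda k_i .
\]
Since $\varphi'\ge1$ and $|k_{i+1}-\lambda k_i|\le C\theta^i$, we get $|z_i|\le|z_{i+1}|+C\theta^i$, and hence $|z_i|\le C\theta^i$.

The function $D=\log\varphi'$ is smooth and periodic, so $w_i=D(x_i)-D(y_i)$ satisfies $|w_i|\le C\theta^i$. From $y_n'=x_n'$ and the chain rule,
\[
\log(y_i'/x_i')=\sum_{j=i}^{n-1}w_j=O(\theta^i).
\]
As $x_i'\le L^i$, it follows that
\[
|w_i'|\le|D'(x_i)-D'(y_i)|\,x_i'+|D'(y_i)|\,|x_i'-y_i'|\le C\theta^iL^i .
\]
Therefore
\[
|w_i(x)-w_i(y)|\le C\theta^i\min(1,L^i|x-y|)\le C(\theta L^\beta)^i|x-y|^\beta .
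\]
So the functions $\log g_n'=\sum_{i<n}w_i$ are uniformly bounded and uniformly $\beta$-H\"older. By the Arzel\`a--Ascoli theorem, $H^{-1}gH$ is a $C^{1+\beta}$ diffeomorphism.
\end{proof}

\section{$C^1$ actions of affine groups}\label{s:C1}

In this section and the next, $\lambda>1$ and $(A,\gl)$ is a pair with $1\in A$.

\subsection{From actions to measures}

\begin{dfn}\label{d:adm}
A periodic Radon measure $\mu$ on $\R$, with full support and $\mu([0,1))=1$, is \emph{admissible} if for each $\gamma\in\Aff(A,\gl)$ there is a locally bounded function $D_\gamma\colon\R\to\R$, continuous outside a countable set, such that
\[
\mu(\gamma E)=\int_Ee^{D_\gamma}\,d\mu\qquad\text{for all Borel sets }E.
\]
It is \emph{$\alpha$-admissible}, where $0<\alpha\le1$, if $D_\gamma$ can be chosen with the following further property. Every bounded interval is a finite union of intervals, on each of which $\osc(D_\gamma,I)\le C\mu(I)^\alpha$ holds for some $C$ and all subintervals $I$.
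\end{dfn}

We allow atoms, because a semiconjugacy may collapse intervals. The following lemma is the source of admissible measures.

\begin{lem}\label{l:push}
Let $\pi\colon\R\to J$ be a continuous nondecreasing surjection onto an open interval, and $\nu=\pi_*\Leb$. Suppose that $\pi\circ\widetilde\eta=\eta\circ\pi$, where $\widetilde\eta\in\Diff^1_+(\R)$ and $\eta$ is a homeomorphism of $J$. Let $d_\eta(x)$ be the logarithm of the mean of $\widetilde\eta\,'$ on $\pi^{-1}(x)$, or of its value if this fibre is a point.

Then $\nu$ is a Radon measure with full support, and $\nu(\eta E)=\int_Ee^{d_\eta}d\nu$. The function $d_\eta$ is locally bounded, and is continuous at each point that is not an atom of $\nu$. If $\widetilde\eta\,'$ is locally $\alpha$-H\"older, then $\osc(d_\eta,I)\le C\nu(I)^\alpha$ for all intervals $I$ in a given compact subset of $J$.
\end{lem}

\begin{proof}
The map $\pi$ is proper and $\pi^{-1}(\eta E)=\widetilde\eta(\pi^{-1}E)$, so the formula is a change of variables. The number $d_\eta(x)$ is a value of $\log\widetilde\eta\,'$ on the fibre over $x$. Hence $\osc(d_\eta,I)$ is at most the oscillation of $\log\widetilde\eta\,'$ on the interval $\pi^{-1}(I)$, whose length is $\nu(I)$. The remaining assertions follow.
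\end{proof}

Let $\mu$ be admissible. We shall often use that, for a bounded interval $I$ with nonempty interior,
\begin{equation}\label{e:mean}
\inf_ID_\gamma\le\log\frac{\mu(\gamma I)}{\mu(I)}\le\sup_ID_\gamma .
\end{equation}
We write $c_a$ for $D_\gamma$ when $\gamma$ is the translation by $a\in A$, and $\phi$ when $\gamma=f_\lambda$. We keep their values on $[0,1)$ and redefine them elsewhere as follows. Since $\mu$ is periodic, we may take $c_a$ periodic. Since $\lambda(x+j)=\lambda x+j\lambda$, we may take, for $x\in[0,1)$ and $j\ge1$,
\begin{equation}\label{e:phi}
\phi(x+j)=\phi(x)+\sum_{i=0}^{j-1}c_\lambda(\lambda x+i\lambda),\qquad
\phi(x-j)=\phi(x)-\sum_{i=1}^{j}c_\lambda(\lambda x-i\lambda).
\end{equation}
These functions are still continuous outside a countable set, they satisfy \eqref{e:mean}, and
\begin{equation}\label{e:growth}
|\phi(y)|\le C(1+|y|)\qquad(y\in\R).
\end{equation}

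\subsection{An averaging operator}

Let $\delta=\frac12\min(1,\lambda-1)$. Fix a Schwartz function $\psi\ge0$ with $\int_\R\psi=1$ whose Fourier transform $\widehat\psi(\xi)=\int_\R\psi(y)e^{-2\pi i\xi y}dy$ is supported in $(-\delta,\delta)$. For instance, normalize the squared modulus of the Fourier transform of a bump function with small support. As $\psi$ is a probability density, $|\widehat\psi|<1$ away from $0$, and its maximum at $0$ is nondegenerate. Hence
\begin{equation}\label{e:gauss}
|\widehat\psi(\xi)|\le e^{-c\xi^2}\qquad(\xi\in\R).
\end{equation}
For a bounded periodic function $w$, define the periodic function
\[
Pw(x)=\sum_{j\in\Z}\psi(x+j)\,w(\lambda(x+j)).
\]
Poisson summation gives $\sum_j\psi(x+j)=1$, so $P$ is positive and $P1=1$. The image of $\psi(y)dy$ under $y\mapsto\lambda y \bmod 1$ is Lebesgue measure, because $\widehat\psi(\lambda k)=0$ for all integers $k\ne0$. Thus $\int Pw=\int w$, and Jensen's inequality gives $\|Pw\|_2\le\|w\|_2$.

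For $k\in\Z$, put $k_0=k$, let $k_{n+1}$ be an integer nearest to $\lambda k_n$, and put $\varepsilon_n=k_{n+1}-\lambda k_n$. Poisson summation also gives $Pe_k=\sum_l\widehat\psi(l-\lambda k)e_l$. Only the term $l=k_1$ can be nonzero, so
\begin{equation}\label{e:char}
P^ne_k=\Big(\prod_{i<n}\widehat\psi(\varepsilon_i)\Big)e_{k_n}.
\end{equation}
We call $k\ne0$ \emph{resonant} if this product does not tend to $0$.

We use Pisot's theorem \cite{Pisot} (see \cite[Ch.~I]{Salem}): \emph{if $\lambda>1$ and $\xi\ne0$ are real and $\sum_n\|\xi\lambda^n\|^2<\infty$, then $\lambda$ is a Pisot number.} It plays the same role here as in Salem's study of Fourier transforms of Bernoulli convolutions \cite{Salem}.

\begin{lem}\label{l:res}
If $k$ is resonant, then $\lambda$ is a Pisot number, and $k_n-\xi\lambda^n\to0$ for some $\xi\ne0$.
\end{lem}

\begin{proof}
We have $|\varepsilon_n|<\delta$ for all $n$, and $\sum\varepsilon_n^2<\infty$ by \eqref{e:gauss}. Put $\xi=k+\sum_{i\ge0}\lambda^{-i-1}\varepsilon_i$. Then $|\xi-k|\le\delta/(\lambda-1)\le1/2$, so $\xi\ne0$. The sequence $\xi\lambda^n-k_n=\sum_{i\ge0}\lambda^{-i-1}\varepsilon_{n+i}$ is square summable, and Pisot's theorem applies.
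\end{proof}

The next lemma contains two classical facts on Pisot numbers, in the form that we need.

\begin{lem}\label{l:arith}
Let $\lambda$ be a Pisot number with minimal polynomial $p$ of degree $d$. Let $m_n$ be integers with $m_n-\xi\lambda^n\to0$, where $\xi\ne0$.
\begin{enumerate}[(1)]
\item We have $p'(\lambda)\xi\in\Zl$.
\item If $d\ge2$, there is $c>0$ such that $\max_{1\le l<d}\|\lambda^lm_n\|\ge c\,\theta(\lambda)^n$ for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $p(X)=\sum p_lX^l$ and $p(X)/(X-\lambda)=\sum_{l<d}q_lX^l$, with $q_l\in\Z[\lambda]$. Put $s_n=\sum q_lm_{n+l}$. Then $s_{n+1}-\lambda s_n=\sum p_lm_{n+l}$ is an integer tending to $0$. So $s_n=\zeta\lambda^n$ for all large $n$, for some $\zeta\in\Zl$. Dividing by $\lambda^n$ and passing to the limit gives $\zeta=p'(\lambda)\xi\ne0$. This proves (1).

Let $z\mapsto z^*$ be a complex embedding of $\Q(\lambda)$ with $|\lambda^*|=\theta(\lambda)$. Since $\sum q_l^*\lambda^l=p(\lambda)/(\lambda-\lambda^*)=0$, for large $n$ we have
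\[
\sum_{l=1}^{d-1}q_l^*\,(m_{n+l}-\lambda^lm_n)=\zeta^*(\lambda^*)^n.
\]
Each difference on the left tends to $0$, so its modulus is eventually $\|\lambda^lm_n\|$. This proves (2).
\end{proof}

\subsection{Uniform scaling}

\begin{prop}\label{p:C1}
If $(A,\gl)$ is not a Pisot pair and $\mu$ is admissible, then
\[
\lim_{t\to0^+}\frac{\log\mu([x,x+t))}{\log t}=1\qquad\text{uniformly in }x\in\R.
\]
\end{prop}

\begin{proof}
We first remove the resonances, if there are any. Let $k$ be resonant, and let $\xi$ be given by Lemma~\ref{l:res}. Then $\lambda$ is a Pisot number. As the pair is not a Pisot pair, there is $a(k)\in A$ with $p'(\lambda)\xi a(k)\notin\Zl$. By Lemma~\ref{l:arith}(1), applied to the integers nearest to $a(k)k_n$, the sequence $\|a(k)k_n\|$ does not tend to $0$.

Consider the countable set formed by $0$ and all the $a(k)$. Choose a probability measure $\sigma$ on it, positive at each point, with $\sum_a\sigma(a)\sup|c_a|<\infty$. Put
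\[
Rw(x)=\sum_a\sigma(a)w(x+a),\qquad Q=RP.
\]
The operator $Q$ is positive and $Q1=1$.

\begin{claim}
For every continuous periodic function $w$, we have $Q^nw\to\int w$ uniformly.
\end{claim}

\begin{proof}[Proof of Claim]
By density it suffices to take $w=e_k$ with $k\ne0$. With $b(l)=\sum_a\sigma(a)e_l(a)$, we have
\[
Q^ne_k=\Big(\prod_{i<n}\widehat\psi(\varepsilon_i)\,b(k_{i+1})\Big)e_{k_n}.
\]
As $|b|\le1$, this tends to $0$ if $k$ is not resonant. If $k$ is resonant and $a=a(k)$, then
\[
|b(k_n)|\le1-\sigma(0)-\sigma(a)+\big|\sigma(0)+\sigma(a)e^{2\pi iak_n}\big|.
\]
The right side is bounded away from $1$ along a subsequence, so the product again tends to $0$.
\end{proof}

Put $u_t(x)=\log\mu([x,x+t))$. These functions are periodic, and they are uniformly bounded for $t\in[\lambda^{-1},1]$ because $\mu$ has full support. Set
\[
\Phi_t=Qu_{\lambda t}-u_t=R(Pu_{\lambda t}-u_t)+(Ru_t-u_t).
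\]
We now bound $\Phi_t$ between continuous functions. For a locally bounded function $w$ and $0<s\le1$, let
\[
w^{s,+}(x)=\frac1s\int_{x-s}^x\ \sup_{[y,y+2s]}w\ dy,
\]
and define $w^{s,-}$ in the same way with the infimum. These functions are continuous, they satisfy $w^{s,-}(x)\le w\le w^{s,+}(x)$ on $[x,x+s]$, and as $s\to0$ they tend to $w$ at its points of continuity. Define
\[
\Phi^{s,\pm}=R\Big(\sum_{j}(\psi\,\phi^{s,\pm})(\cdot+j)\Big)+\sum_a\sigma(a)\,c_a^{s,\pm}.
\]
By \eqref{e:growth} and the choice of $\sigma$, the series converge uniformly on $[0,1]$. So $\Phi^{s,\pm}$ are continuous periodic functions. By dominated convergence,
\[
\lim_{s\to0}\int\Phi^{s,\pm}=\chi:=\int_\R\psi\phi+\sum_a\sigma(a)\int c_a .
\]
On the other hand,
\[
(Pu_{\lambda t}-u_t)(x)=\sum_j\psi(x+j)\big[u_{\lambda t}(\lambda(x+j))-u_t(x+j)\big].
\]
Apply \eqref{e:mean} to each bracket, and to each difference $u_t(x+a)-u_t(x)$. This gives
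\begin{equation}\label{e:sandwich}
\Phi^{s,-}\le\Phi_t\le\Phi^{s,+}\quad\text{everywhere, for }0<t\le s.
\end{equation}

For small $t$, let $n=n(t)$ be such that $\lambda^nt\in(\lambda^{-1},1]$. Then
\[
Q^nu_{\lambda^nt}-u_t=\sum_{i=0}^{n-1}Q^i\Phi_{\lambda^it},
\]
and the first term on the left is bounded independently of $t$. Fix $s$. The number of indices $i<n$ with $\lambda^it>s$ is bounded independently of $t$, and the corresponding terms are bounded, by \eqref{e:sandwich} with $s=1$. The other terms lie between $Q^i\Phi^{s,-}$ and $Q^i\Phi^{s,+}$. By the Claim,
\[
\int\Phi^{s,-}-o(1)\le-\frac{u_t(x)}{n}\le\int\Phi^{s,+}+o(1)\qquad(t\to0),
\]
uniformly in $x$. As $s$ is arbitrary, $u_t(x)/\log t\to\chi/\log\lambda$ uniformly. Finally $\int e^{u_t}=t$ by Fubini's theorem, so this limit is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:affine}]
Rescale so that $1\in A$, and choose $\lambda$ as in Remark~\ref{r:cyclic}. The diffeomorphism $\rho(g)$ moves every point to the right, so after a $C^1$ conjugacy it is the unit translation. By Lemma~\ref{l:push}, the measure $\mu=\pi_*\Leb$ is then admissible. By Proposition~\ref{p:C1} it has no atoms, so $\pi$ is injective.

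Let $\gamma$ have slope $s<1$ and fixed point $x$. The intervals $\rho(\gamma)^n(\pi^{-1}[x,x+1))$ shrink to $\pi^{-1}(x)$, so the ratio of consecutive lengths tends to the derivative of $\rho(\gamma)$ at that point. These lengths are $\mu([x,x+s^n))=s^{n+o(n)}$, so the derivative is $s$. For $s>1$, use $\gamma^{-1}$.
\end{proof}

\section{$C^{1+\alpha}$ actions with Pisot slopes}\label{s:Holder}

In this section $\lambda$ is a Pisot number of degree $d\ge2$. We write $\theta=\theta(\lambda)$ and $\alpha=\alpha(\lambda)$, so that $\theta=\lambda^{-\alpha}$. By \eqref{e:degree}, either $\alpha<1$, or $\alpha=1$ and $d=2$. We fix an $\alpha$-admissible measure $\mu$, and keep the notation $u_t(x)=\log\mu([x,x+t))$.

\subsection{The case $\alpha<1$}

Write $\omega_tw(x)=\osc(w,[x,x+t))$.

\begin{lem}\label{l:osc}
For $a\in A$, $j\in\Z$ and $0<t\le1$, we have
\[
\int\omega_tc_a\le C_a\,t^\alpha,\qquad\int_j^{j+1}\omega_t\phi\le C(1+|j|)\,t^\alpha .
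\]
If $\alpha<1$ and $\mu$ is singular with respect to Lebesgue measure, then $\int\omega_tc_a=o(t^\alpha)$ as $t\to0$.
\end{lem}

\begin{proof}
Split $[0,1)$ into finitely many pieces as in Definition~\ref{d:adm}. The set of $x\in[0,1)$ for which $[x,x+t)$ is not inside one piece has measure $O(t)$. Hence
\[
\int\omega_tc_a\le C_at+C_at^\alpha\int_0^1\Big(\frac{\mu([x,x+t))}{t}\Big)^\alpha dx .
\]
The integrand has norm $1$ in $L^{1/\alpha}$, which gives the first bound. That bound extends trivially to $t>1$. If $\alpha<1$, the integrands are uniformly integrable. If $\mu$ is also singular, they tend to $0$ almost everywhere. This gives the last assertion.

The same argument gives the bound for $\phi$ when $j=0$. For general $j$ and $x\in[0,1-t]$, formula \eqref{e:phi} bounds $\omega_t\phi(x+j)$ by $\omega_t\phi(x)$ plus $|j|$ terms of the form $\omega_{\lambda t}c_\lambda(\lambda x+i\lambda)$. Each of these has integral $O(t^\alpha)$, uniformly in $i$. For $x\in(1-t,1)$, use \eqref{e:growth}.
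\end{proof}

\begin{prop}\label{p:Holder}
If $\alpha<1$, then $\mu([0,1/N))\le C/N$ for all integers $N\ge2$.
\end{prop}

\begin{proof}
Fix $N$. Divide $I=[x,x+\lambda^{-n})$ into $N$ consecutive half-open intervals $I_1,\ldots,I_N$ of equal length, and put
\[
v_n(x)=\log\frac{\mu(I_2)}{\mu(I_1)},\qquad V_n(x)=\max_{i,j}\log\frac{\mu(I_i)}{\mu(I_j)}.
\]
Each of these functions is bounded and periodic, and $\int v_n=0$.

By \eqref{e:mean}, replacing $I$ by $\gamma I$ changes each logarithm above by at most $\osc(D_\gamma,I)$. Therefore both $|Pv_{n-1}-v_n|(x)$ and $|PV_{n-1}-V_n|(x)$ are at most
\[
\sum_j\psi(x+j)\,\omega_{\lambda^{-n}}\phi(x+j).
\]
This function is bounded independently of $n$ by \eqref{e:growth}, and has mean $O(\theta^n)$ by Lemma~\ref{l:osc}. So its $L^2$ norm is $O(\theta^{n/2})$. Since $P$ does not increase $L^2$ norms, we obtain
\begin{equation}\label{e:shadow}
\|v_n-P^{n-m}v_m\|_2\le M\theta^{m/2},\qquad\|V_n-P^{n-m}V_m\|_2\le M\theta^{m/2}\qquad(n\ge m\ge0),
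\end{equation}
where $M$ does not depend on $m$, $n$ or $N$.

\begin{claim}
We have $\|v_n\|_2\to0$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose first that $\mu$ is not singular. Translation by $\lambda$ preserves the class of $\mu$, hence the class of its absolutely continuous part. The density of this part is therefore positive almost everywhere, by ergodicity of irrational rotations. By the Lebesgue differentiation theorem, $v_n\to0$ almost everywhere. By \eqref{e:shadow},
\[
\|v_n\|_2\le\big\|\min(|v_n|,\sup|v_m|)\big\|_2+M\theta^{m/2}.
\]
The Claim follows by letting $n\to\infty$ and then $m\to\infty$.

Suppose now that $\mu$ is singular. For fixed $a\in A$, Lemma~\ref{l:osc} gives
\[
\sup_{l\in\Z}\,|e_l(a)-1|\,|\widehat v_n(l)|\le\|v_n(\cdot+a)-v_n\|_1\le\int\omega_{\lambda^{-n}}c_a=o(\theta^n).
\]
We apply this to $a=\lambda,\ldots,\lambda^{d-1}$. If $k$ is resonant and $m$ is fixed, Lemmas~\ref{l:res} and~\ref{l:arith}(2) show that, for each large $n$, one of these values of $a$ satisfies $\|ak_{n-m}\|\ge c\theta^n$. Hence
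\begin{equation}\label{e:coeff}
\widehat v_n(k_{n-m})\to0\qquad(n\to\infty).
\end{equation}
Fix $m$, and choose a trigonometric polynomial $w$ with $\|v_m-w\|_2\le\theta^{m/2}$. Let $E_n$ be the span of $1$ and of the characters $e_{k_{n-m}}$, where $k$ runs over the finitely many resonant frequencies of $w$. By \eqref{e:char}, the $L^2$ distance from $P^{n-m}w$ to $E_n$ tends to $0$. By \eqref{e:shadow}, the distance from $v_n$ to $E_n$ is then at most $(M+1)\theta^{m/2}+o(1)$. The orthogonal projection of $v_n$ onto $E_n$ tends to $0$, by \eqref{e:coeff} and $\int v_n=0$. So $\limsup_n\|v_n\|_2\le(M+1)\theta^{m/2}$, and $m$ is arbitrary.
\end{proof}

Since $0\le V_n(x)\le\sum_{i=0}^{N-2}|v_n(x+i\lambda^{-n}/N)|$, the Claim gives $\int V_n\to0$. As $P$ preserves means, \eqref{e:shadow} with $m=0$ yields $\int V_0\le M$. So $V_0(x)\le M$ for some $x$. This gives a partition of the circle into $N$ arcs of length $1/N$, each of mass at most $e^M/N$. Two of them cover $[0,1/N)$.
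\end{proof}

\subsection{The case $\alpha=1$}

Here the argument is the classical proof of the Denjoy--Koksma inequality \cite{Herman}.

\begin{prop}\label{p:Lip}
If $\alpha=1$, then $\limsup_{t\to0^+}\log\mu([0,t))/\log t>0$.
\end{prop}

\begin{proof}
There is a periodic Radon measure $\kappa$ with $\osc(c_\lambda,I)\le\kappa(I)$ for all intervals $I$: take a multiple of $\mu$, and add Dirac masses at the ends of the pieces in Definition~\ref{d:adm}.

Let $p/q$ be a convergent of $\lambda$ and $t=|q\lambda-p|<1/q$. The function $w=u_t(\cdot+\lambda)-u_t$ has mean zero. For any $x$, the intervals $J_i=x+[ip/q,(ip+1)/q)$, $0\le i<q$, tile the circle. Thus
\[
u_t(x+q\lambda)-u_t(x)=\sum_{i=0}^{q-1}\Big(w(x+i\lambda)-q\int_{J_i}w\Big).
\]
If $y\in J_i$ or $y=x+i\lambda$, then $[y,y+t)$ lies in $J_i'=x+[(ip-1)/q,(ip+2)/q)$. By \eqref{e:mean}, the $i$-th term has modulus at most $\kappa(J_i')$. So the sum has modulus at most $K=3\kappa([0,1))$. As $q\lambda\equiv\pm t\pmod 1$, we get
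\[
\mu([0,2t))\ge(1+e^{-K})\,\mu([0,t)).
\]
Let $t_n$ be the value of $t$ for the $n$-th convergent. Then $t_n\ge2t_{n+2}$, so $\mu([0,t_n))\le Ce^{-cn}$. The quadratic irrational $\lambda$ has bounded partial quotients, so $t_n\ge e^{-Cn}$ for $n\ge1$. The proposition follows.
\end{proof}

\section{Actions of piecewise affine groups}\label{s:PL}

\subsection{Reduction to the natural action}

Fix a pair $(A,\gl)$ and put $A_0=(\lambda-1)A$. For an open interval $J$, let $B(J)$ be the group of elements of $G(\R;A,\gl)$ supported in a compact subset of $J$. Let $S(J)$ be its commutator subgroup.

We use the criterion of Bieri and Strebel \cite[Thm.~A4.1]{BS}: \emph{if two compact intervals have endpoints in $A$ and positive lengths congruent modulo $A_0$, then some piecewise affine homeomorphism with slopes in $\gl$ and finitely many breakpoints, all in $A$, maps one onto the other.}

\begin{lem}\label{l:ext}
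Let $\gamma$ be $h_\lambda$ or an element of $\Aff(A_0,\gl)$. If $K$ is a compact interval with $K\cup\gamma K\subset J$, then some element of $S(J)$ agrees with $\gamma$ on $K$.
\end{lem}

\begin{proof}
Enlarge $K$ so that its endpoints are in $A$, and choose $a,b\in A\cap J$ with $K\cup\gamma K\subset(a,b)$. We have $\gamma(x)-x\in A_0$ for $x\in A$. So the criterion extends $\gamma|_K$ to an element $\eta\in B(J)$ supported in $[a,b]$. Extending in the same way a suitable contraction in $\Aff(A_0,\gl)$, we find $\zeta\in B(J)$ with $\zeta([a,b])\cap[a,b]=\emptyset$. Then $\eta\zeta\eta^{-1}\zeta^{-1}$ agrees with $\eta$ on $[a,b]$.
\end{proof}

A group of increasing homeomorphisms of $J$ is \emph{locally moving} if, for each open subinterval $J'$, the elements supported in $J'$ have no common fixed point in $J'$. By Lemma~\ref{l:ext}, applied in subintervals, $S(J)$ is locally moving and acts minimally on $J$. We need two results from \cite[Introduction]{BMRT} on a locally moving group $G$.
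\begin{enumerate}[(a)]
\item If $G_c$ denotes the subgroup of compactly supported elements, then $[G_c,G_c]$ is simple.
\item (Rigidity of $C^1$ actions.) Every action of $G$ on $\R$ by increasing $C^1$ diffeomorphisms without global fixed points is semiconjugate either to the natural action, or to a nonfaithful action without global fixed points.
\end{enumerate}

\begin{lem}\label{l:semi}
Let $\rho$ be a nontrivial $C^1$ action of $S(J)$ on a connected one-manifold. There are an invariant open interval $U$ and a continuous monotone surjection $\pi\colon U\to J$ such that $\pi\circ\rho(\eta)=\eta\circ\pi$ for all $\eta\in S(J)$.
\end{lem}

\begin{proof}
By (a), applied to $B(J)$, the infinite group $S(J)$ is simple. So it is perfect, and $\rho$ preserves orientation.

Suppose that the manifold is a circle. The group $S(J)$ has no nonabelian free subgroup \cite{BrinSquier}, so it preserves a probability measure \cite{Margulis}. The rotation number is then a morphism to an abelian group, and hence vanishes. Thus the support of the measure is fixed pointwise.

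In all cases, a component $U$ of the complement of the set of global fixed points is an invariant open interval. Nonfaithful actions of $S(J)$ are trivial, so (b) gives a monotone equivariant map $\pi\colon U\to J$. Its image is dense by minimality, so $\pi$ is continuous and onto.
\end{proof}

\subsection{Proof of the classification}

\begin{prop}\label{p:trivial}
If $r(A,\gl)\le r<\infty$, then every $C^r$ action of $S(J)$ on a connected one-manifold is trivial.
\end{prop}

\begin{proof}
Conjugate by $x\mapsto(x-x_0)/s$, where $x_0\in A\cap J$ and $s\in A_0$ is small and positive. This rescales $A$, and lets us assume that $1\in A_0$ and $[-1,2]\subset J$. Rescaling does not change the threshold; in particular $r(A_0,\gl)=r(A,\gl)$.

Suppose that $\rho$ is a nontrivial $C^r$ action, and take $U$ and $\pi$ from Lemma~\ref{l:semi}. Identify $U$ smoothly with $\R$, in such a way that $\pi$ is nondecreasing and $\nu=\pi_*\Leb$ gives mass $1$ to $[0,1)$. Let $\mu$ be the periodic measure that agrees with $\nu$ on $[0,1)$. For $\eta\in S(J)$, let $d_\eta$ be given by Lemma~\ref{l:push}.

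We check that $\mu$ is admissible for $(A_0,\gl)$. Let $\gamma\in\Aff(A_0,\gl)$. The nonempty intervals $W=[i,i+1)\cap\gamma^{-1}[j,j+1)$, with $i,j\in\Z$, form a locally finite partition of $\R$. The map $x\mapsto\gamma(x+i)-j$ belongs to $\Aff(A_0,\gl)$ and sends $W-i\subset[0,1)$ into $[0,1)$. By Lemma~\ref{l:ext}, it agrees on $W-i$ with some $\eta\in S(J)$. So we may take $D_\gamma(x)=d_\eta(x-i)$ on $W$.

If the pair is a Pisot pair, then $\lambda$ is irrational, since the threshold is finite. In that case $r\ge1+\alpha(\lambda)$, and Lemma~\ref{l:push} shows that $\mu$ is $\alpha(\lambda)$-admissible. Hence one of Propositions~\ref{p:C1}, \ref{p:Holder} and~\ref{p:Lip} always applies, and gives
\begin{equation}\label{e:positive}
\limsup_{t\to0^+}\frac{\log\nu([0,t))}{\log t}>0.
\end{equation}
In particular $0$ is not an atom of $\nu$, so $\pi^{-1}(0)$ is a single point $y$.

Choose $\eta\in S(J)$ that agrees with $h_\lambda$ near $0$. The map $\rho(\eta)$ fixes $y$. It also fixes the endpoints of the fibres $\pi^{-1}(x)$ for small $x<0$, and these accumulate at $y$. Therefore $\rho(\eta)'(y)=1$, and $d_\eta(x)\to0$ as $x\to0$. It follows that $\nu([0,\lambda t))/\nu([0,t))\to1$ as $t\to0$, and so $\log\nu([0,\lambda^{-n}))=o(n)$. By monotonicity in $t$, this contradicts \eqref{e:positive}.
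\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Clearly (1) implies (2).

Suppose that (3) fails. By Remark~\ref{r:cyclic}, there is $\lambda\in\Lambda$, $\lambda>1$, with $r(A,\gl)\le r$. The group $G$ contains the corresponding group $S(J)$ for a small interval $J$. By Proposition~\ref{p:trivial}, $S(J)$ lies in the kernel of every $C^r$ action. So (2) fails.

Suppose that (3) holds. Then $(A,\Lambda)$ is a Pisot pair, and after rescaling $A\subset\Zl$. Let $H$ be given by Proposition~\ref{p:smooth}. Every element of $G(I;A,\Lambda)$ extends to an element of $G_\lambda$, so $H$ conjugates this group into $\Diff^r_+(H^{-1}(I))$.

The lifts to $\R$ of the elements of $T(\ell;A,\Lambda)$ agree locally with elements of $G_\lambda$, so their conjugates by $H$ are $C^r$ diffeomorphisms. They commute with the conjugate of $x\mapsto x+\ell$. This conjugate is a $C^r$ diffeomorphism without fixed points, so it is $C^r$ conjugate to a translation. Passing to the quotient circle gives (1).
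\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:G} and~\ref{t:Stein}]
The pair $(\Zl,\gl)$ is a Pisot pair exactly when $\lambda$ is a Pisot number, which gives Theorem~\ref{t:G}. The slope group of a Thompson--Stein group with $k\ge2$ is not cyclic, so its threshold is $1$. The last statement of Theorem~\ref{t:Stein} follows because $T(2,3)$ is simple (see \cite{Stein,Liousse}).
\end{proof}

\subsection{The kernel for transcendental slopes}

For Galois hyperbolic $\lambda$, the theorem of \cite{BLT} exhibits the element $[g,h_\lambda gh_\lambda^{-1}]$ in the kernel of every morphism $G_\lambda\to\Diff^1_+([0,1])$. Whether the same holds for other $\lambda$ is left open there. Although the kernel is never trivial, it need not contain this element.

\begin{prop}
If $\lambda>1$ is transcendental, there is a morphism $G_\lambda\to\Diff^1_+([0,1])$ whose kernel does not contain $[g,h_\lambda gh_\lambda^{-1}]$.
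\end{prop}

\begin{proof}
Let $A=\Zl$ and $\Gamma=\Aff(A,\gl)\cong\Z\wr\Z$. Let $N$ be the free nilpotent group of class $3$ on generators $\bar f,\bar g$, and let $Z=[N,[N,N]]$. The conjugates of $\bar g$ commute modulo $Z$, so $f_\lambda\mapsto\bar f$, $g\mapsto\bar g$ defines a morphism $\Gamma\to N/Z$. The fibre product $\widetilde\Gamma=\Gamma\times_{N/Z}N$ is a central extension of $\Gamma$ by $Z$, and it acts on $\R$ through $\Gamma$.

The stabilizer of $0$ in $\widetilde\Gamma$ is the abelian group $L_0\times Z$, where $L_0$ is generated by $(f_\lambda,\bar f)$. So for $b\in A$, the group $L_b=\gamma L_0\gamma^{-1}$ does not depend on the choice of $\gamma\in\widetilde\Gamma$ with $\gamma(0)=b$. It projects isomorphically onto the stabilizer of $b$ in $\Gamma$.

Call a \emph{lift} of $\eta\in G_\lambda$ a function $x\mapsto\widetilde\eta_x\in\widetilde\Gamma$, defined and locally constant outside a finite subset of $A$, such that $\widetilde\eta_x$ projects to the affine germ of $\eta$ at $x$, and $\widetilde\eta_{b-}^{\,-1}\widetilde\eta_{b+}\in L_b$ for all $b\in A$. Proceeding from left to right, we see that a lift exists and is unique up to a constant factor in $Z$. By the definition of the groups $L_b$, the function $x\mapsto\widetilde\eta_{\zeta(x)}\widetilde\zeta_x$ is a lift of $\eta\zeta$. Taking the values near $-\infty$ and $+\infty$, and projecting to $N$, we obtain a morphism
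\[
G_\lambda\longrightarrow(N\times N)/\{(z,z):z\in Z\},\qquad g\mapsto(\bar g,\bar g),\quad h_\lambda\mapsto(1,\bar f).
\]
It sends $[g,h_\lambda gh_\lambda^{-1}]$ to the class of $(1,[\bar g,[\bar f,\bar g]])$, which is nontrivial. The target is a central extension of $(N/Z)^2$ by $Z$, so it is finitely generated, torsion-free and nilpotent. Every such group embeds in $\Diff^1_+([0,1])$, by a theorem of Farb and Franks \cite{FF}.
\end{proof}

\end{document}
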